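\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\delbar}{\overline{\partial}}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\vcd}{vcd}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Out}{Out}
\newcommand{\step}[2]{\medskip\noindent\textbf{Step #1:} \emph{#2}\par\smallskip}

\title[Simple type and symplectic hypersurfaces]{Simple type for polyfold invariants of aspherical manifolds and positivity of symplectic hypersurfaces}
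\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Above dimension four, little is known about when a positive-dimensional moduli space of pseudoholomorphic curves can support a nonzero invariant.
We prove that on a closed aspherical symplectic manifold of any dimension, every polyfold invariant of $\pi_1$-injective curves of any positive genus vanishes unless the virtual dimension is zero.
As an application, the genus one Gromov--Witten invariants of such a manifold vanish in all classes with nonzero first Chern number. For projective manifolds this is a consequence of Mori's bend-and-break.

We also prove a version for manifolds which only map to an aspherical space, and deduce a positivity inequality and an adjunction inequality for symplectic hypersurfaces in all dimensions.
As an application, we find in every dimension codimension two homology classes of positive volume, in manifolds without spheres, no multiple of which contains a symplectic submanifold.
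\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Polyfold invariants of stable curves}

Let $(X,\omega)$ be a closed symplectic manifold of dimension $2n$ with a compatible almost complex structure $J$. Hofer, Wysocki, and Zehnder describe its moduli spaces of curves as follows.

\begin{theorem}[{\cite[Thms.~1.7, 1.10, 1.11]{HWZGW}}]\label{thm:hwz}
The unmarked stable curves of genus $g$ and class $A\in H_2(X;\Z)$ form a polyfold $\cZ_{A,g}$. The Cauchy--Riemann operator $\delbar_J$ is a naturally oriented sc-Fredholm section over $\cZ_{A,g}$ of index $2k$, where
\begin{equation}\label{eq:k}
k=c_1(A)-(n-3)(g-1).
\end{equation}
\end{theorem}

A \textbf{polyfold invariant} is obtained by pulling back a cohomology class along a map from the polyfold to a closed orbifold, and integrating it over the perturbed zero set of $\delbar_J$. Schmaltz \cite{Sch} proved that such invariants do not depend on the choices made in building the polyfold, and showed how to pull back perturbations along maps of polyfolds. With the definition settled, one would like to know which values the invariants can take. The first question is when they can be nonzero for $k>0$.

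Two cases are well understood. If $X$ is projective and has no rational curves, then $c_1\le 0$ on all curves by Mori's theorem \cite{Mori}, so $k\le0$ whenever $g=1$ or $n\ge3$. In dimension four, Taubes proved that manifolds with $b^+>1$ have \emph{simple type}, meaning that only zero-dimensional moduli spaces contribute to his invariant \cite{TauSW}; see \cite{Liu} for $b^+=1$. Neither algebraic geometry nor Seiberg--Witten theory is available for a general symplectic manifold. Indeed, some consequences of Mori theory fail: Wu \cite{Wu} constructs aspherical symplectic manifolds with $c_1\cdot[\omega]^{n-1}>0$.

\subsection{Simple type for incompressible curves}

Let $K$ be a connected aspherical CW complex of finite dimension, let $\pi=\pi_1(K)$, and let $f:X\to K$ be continuous. The main example is $K=X$.

A \textbf{surface subgroup} is a subgroup $S\subset\pi$ isomorphic to the fundamental group of a closed orientable surface of genus $g\geq1$, together with a generator $[S]$ of $H_2(S;\Z)$. It is \textbf{essential} if $w([S])\ne0$ for some $w\in H^2(K;\Z)$. A curve $u:\Sigma\to X$ has \textbf{type $S$} if, up to conjugation, $f\circ u$ induces an orientation preserving isomorphism $\pi_1(\Sigma)\to S$. Let $N_\pi(S)$ be the normalizer of $S$ and put
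\[
Q(S):=N_\pi(S)/S .
\]
The polyfold of curves of type $S$ has a classifying map to $BQ(S)$. When $X$ has no $J$-holomorphic spheres, each $\eta\in H^{2k}(Q(S);\Z)$ therefore gives a number $I_{S,A}(\eta)\in\Q$; see Definition~\ref{def:invariant}.

\begin{theorem}[Simple type]\label{thm:main}
Suppose that $X$ contains no nonconstant $J$-holomorphic sphere, and let $S\subset\pi$ be an essential surface subgroup. If $k>0$, then
\[
I_{S,A}(\eta)=0\qquad\text{for all }\eta\in H^{2k}(Q(S);\Z).
\]
\end{theorem}

When $X$ itself is aspherical, there are no other invariants.

\begin{corollary}\label{cor:aspherical}
Let $X$ be a closed aspherical symplectic manifold and let $g\geq1$. On a component of $\cZ_{A,g}$ consisting of $\pi_1$-injective curves, all polyfold invariants vanish unless $c_1(A)=(n-3)(g-1)$.
\end{corollary}

The proof compares the moduli space with a much larger one. Let $p$ be a large prime and $S'\subset S$ a normal subgroup of index $p$. Curves of type $S'$ move in a family of dimension $2kp$, and the $p$-fold covers of curves of type $S$ form a locus of orbifold points in it. The link of this locus is a bundle of lens spaces over the original moduli space. The links of all such loci together bound. On the other hand, the virtual cohomological dimension of $Q(S')$ is bounded independently of $p$. Above that dimension a lens space bundle can bound only if its base is null-homologous modulo $p$. Hence the invariant is divisible by every large prime.

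There are three difficulties. Transversality must be achieved at multiply covered curves with a single valued perturbation; this is possible because $k>0$. The moduli space has other orbifold points, whose links could cancel the one we want; we separate them using Farrell cohomology. Finally, every finite cover used along the way must have degree prime to $p$ on the relevant locus.

The lens space argument goes back to Conner and Floyd \cite{CF}, and its interaction with the fundamental group to Browder and Hsiang \cite{BH}. Using covers of a curve to increase the dimension of its deformation space is Mori's idea. Localization for $\Z/p$ is familiar from Floer theory and quantum Steenrod operations \cite{Sei,Wil}, and the splitting of the linearized operator on a cover is taken from \cite{TauGr,Par,Wen}. We know of no earlier use of these tools to prove a vanishing theorem of the present kind.

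\subsection{Application: Gromov--Witten invariants in genus one}

A torus of positive area in an aspherical manifold is automatically $\pi_1$-injective. So in genus one we obtain a statement about the ordinary invariants.

\begin{corollary}\label{cor:genus-one}
Let $X$ be a closed aspherical symplectic manifold. If $c_1(A)\neq0$, then all genus one Gromov--Witten invariants of $X$ in the class $A$ vanish, for arbitrary insertions from $X$ and from $\overline{\mathcal M}_{1,\ell}$.
\end{corollary}

Thus a nonzero count of tori with $c_1(A)>0$ forces a homotopically nontrivial sphere of some dimension at least two. This is a homotopical form of bend-and-break.

The hypotheses cannot simply be dropped. The nontrivial $S^2$-bundle over $T^2$ has a nonzero count of tori with $c_1(A)=1$. Bielliptic surfaces are aspherical and have nonzero invariants with $g\ge2$ and $k=g-1$ \cite{Blo}, which come from compressible curves. We prove nothing about compressible curves, and we leave open whether Theorem~\ref{thm:main} holds in the presence of spheres.

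\subsection{Positivity and adjunction for symplectic hypersurfaces}

Let $X$ be a closed aspherical symplectic manifold, and let $D\subset X$ be a \textbf{symplectic hypersurface}, that is, a closed symplectic submanifold of real codimension two. We do not assume that $D$ is aspherical. For a surface subgroup $S\subset\pi_1(X)$ of positive area, let $\#(X,S)$ and $\#(D,S)$ be the virtual numbers of curves of type $S$ and virtual dimension zero in $X$ and in $D$.

\begin{theorem}\label{thm:hypersurface}
Let $g\ge1$ be the genus of $S$.
\begin{enumerate}
\item If $\#(X,S)\neq0$, then $D\cdot[S]\geq0$.
\item If $\#(D,S)\neq0$, then $D\cdot[S]\leq 2g-2$.
\end{enumerate}
\end{theorem}

Part (1) does not follow from positivity of intersections, because the curves may lie inside $D$. Both bounds are attained. For (1), take $D=T^2\times\{\mathrm{pt}\}$ in the product of $T^2$ with a surface of genus two. For (2), take the graph of an orientation reversing diffeomorphism in $\Sigma_g\times\Sigma_g$, with the first factor of large area. In both cases $S=\pi_1(D)$.

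\subsection{Application: Hypersurfaces and products with a torus}

Donaldson \cite{Don} represents large multiples of an integral symplectic class by symplectic hypersurfaces. Theorem~\ref{thm:hypersurface} limits how far such existence results can extend.

\begin{corollary}\label{cor:product}
\leavevmode
\begin{enumerate}
\item Let $M$ be a closed aspherical symplectic manifold with $\chi(M)\neq0$. For any symplectic form on $T^2\times M$ deformation equivalent to a product, every symplectic hypersurface $D$ satisfies $D\cdot[T^2]\geq0$.
\item Let $M$ be a product of closed surfaces of genus at least two. If $T^2\times M$, with a product form, is a symplectic hypersurface in a closed aspherical symplectic manifold, then its normal bundle has degree at most zero on $T^2$.
\end{enumerate}
\end{corollary}

For example, suppose $\omega_M$ is integral, $\dim M>0$, and $x\in H^2(T^2;\Z)$ is the positive generator. For large $N$ the class $N[\omega_M]-x$ has positive symplectic volume, but no multiple of it is dual to a symplectic hypersurface.

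\subsection{Organization of the paper}

In \S~\ref{sec:setup} we recall finite-dimensional reductions, define $I_{S,A}$, and determine the homotopy type of the polyfold for an aspherical target. In \S~\ref{subsec:groups} we study the groups $Q(S)$, and in \S~\ref{subsec:cf} we prove a Conner--Floyd lemma for infinite groups. Theorem~\ref{thm:main} is proved in \S~\ref{subsec:proof} and its corollaries in \S~\ref{subsec:corollaries}. Hypersurfaces are treated in \S~\ref{sec:hypersurfaces}. Appendix~\ref{appx} contains the facts we need about linear Cauchy--Riemann operators.

\section{Incompressible curves in polyfold theory}\label{sec:setup}

We use the language of \cite{HWZbook}, which is summarized in \cite[\S~2]{Sch}. From the abstract theory we need the implicit function theorem, the existence of $\mathrm{sc}^+$-sections with a prescribed value at a smooth point, and the existence and cobordism of regular perturbations. No nodal curves occur in the unmarked moduli spaces we consider.

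\subsection{Finite-dimensional reductions}

Let $s$ be a section, with compact zero set, of an oriented vector bundle over an oriented manifold $U$. We write $e(s)\in H_*(U;\Z)$ for the class of the zero set of a transverse, compactly supported perturbation of $s$.

\begin{definition}\label{def:reduction}
Let $\sigma$ be a proper oriented sc-Fredholm section over an M-polyfold $\cY$ modeled on sc-Hilbert spaces. Let $\lambda$ be a linear map from a finite-dimensional oriented vector space $V$ to the $\mathrm{sc}^+$-sections, whose values span the cokernel of $D\sigma$ at every zero of $\sigma$. By the implicit function theorem, a neighborhood $U$ of $\sigma^{-1}(0)\times\{0\}$ in
\[
\{(y,v)\in\cY\times V\mid \sigma(y)=\lambda(v)(y)\}
\]
is a smooth manifold. Put $s(y,v)=v$. We call $(U,V,s)$ a \textbf{reduction} of $\sigma$.
\end{definition}

Along the zero set, $ds$ and $D\sigma$ have the same kernel and cokernel. After shrinking $U$, the orientation of $\sigma$ therefore orients $U$.

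\begin{lemma}\label{lem:reduction}
Reductions exist, and can be chosen equivariant for a given finite group $H$ of symmetries of $\sigma$. For any reduction, the image of $e(s)$ in $H_*(\cY;\Z)$ is the class of the solution set of a regular perturbation of $\sigma$.
\end{lemma}

\begin{proof}
Since $\sigma^{-1}(0)$ is compact, finitely many $\mathrm{sc}^+$-sections $s_1,\dots,s_r$ span all the cokernels. Take $V=\R[H]^r$ and send the basis vectors to the translates of the $s_i$.

For the second claim, multiply $\lambda$ by a cutoff function which equals $1$ near $\sigma^{-1}(0)$ and is supported in a neighborhood that controls compactness. This does not change the germ of the reduction. If $v$ is a small regular value of $s$, then $\lambda(v)$ is a regular perturbation. Its solutions lie near $\sigma^{-1}(0)$, where they form $s^{-1}(v)$.
\end{proof}

We also need the excess formula.

\begin{lemma}\label{lem:excess}
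Let $s$ be a section of $E\to U$ as above. Let $U'\subset U$ be an oriented submanifold containing $s^{-1}(0)$, with normal bundle $\nu$, and suppose that $s'=s|_{U'}$ takes values in an oriented subbundle $E'$. If the normal derivative $\nu\to E/E'$ is injective along $s^{-1}(0)$, then its cokernel $O$ is a bundle near $s^{-1}(0)$, and $e(s)=e(O)\cap e(s')$.
\end{lemma}

\begin{proof}
On a tubular neighborhood, split $E=E'\oplus\nu\oplus O$. Near $s^{-1}(0)$, the linear homotopy from $s$ to $(y,\xi)\mapsto(s'(y),\xi,0)$ has no zeros with $\xi\neq0$, and it is constant on $U'$. Now perturb the first and third entries.
\end{proof}

\subsection{Curves of a given type}

Fix an essential surface subgroup $S$, write $Q=Q(S)$, and assume $\omega(A)>0$; otherwise there are no $J$-curves of type $S$ and class $A$. Conjugation acts trivially on $H_2(K)$, so $N_\pi(S)$ preserves the orientation of $S$.

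Let $K_S\to K$ be the covering with group $S$, and let $X_S\to X$ be its pullback by $f$. The group $Q$ acts freely on $K_S$ and $X_S$ by deck transformations. Let $\cY_{S,A}$ be the set of isomorphism classes of maps $\tilde u:\Sigma\to X_S$ of class $H^3$, from closed Riemann surfaces, such that
\begin{itemize}
\item the composite $\Sigma\to K_S$ is a homotopy equivalence of degree one,
\item the projection $u:\Sigma\to X$ represents $A$.
\end{itemize}

\begin{lemma}\label{lem:type}
The set $\cY_{S,A}$ is an M-polyfold with a proper action of $Q$. The quotient polyfold is the open part of $\cZ_{A,g}$ formed by the curves of type $S$ with smooth domain. If $X$ has no nonconstant $J$-holomorphic sphere, then $Q$ acts cocompactly on the zero set of $\delbar_J$.
\end{lemma}

\begin{proof}
The lifts $\tilde u$ of a given curve of type $S$ which satisfy the first condition form a $Q$-torsor. So the lifted curves form a principal $Q$-covering of the stated open polyfold. It remains to see that this covering has trivial isotropy. If a finite group $\Phi$ of automorphisms of $\Sigma$ preserves $\tilde u$, then $\Sigma\to K_S$ factors through $\Sigma/\Phi$. Its degree, which is one, is then divisible by $|\Phi|$.

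Now consider a Gromov limit of $J$-curves of type $S$. A circle which collapses to a node is null-homotopic in $X$. By injectivity it bounds a disk in the domain. The limit would then contain a tree of spheres, whose leaves are nonconstant by stability. Hence the limit has no nodes, and it has type $S$.
\end{proof}

From now on $X$ has no nonconstant $J$-holomorphic sphere. By Lemma~\ref{lem:vcd} below, which is pure group theory, $Q$ has a torsion-free subgroup $Q_0$ of finite index. Then $\cY_{S,A}/Q_0$ is an M-polyfold on which $\delbar_J$ is proper. A single valued regular perturbation cuts out a closed oriented manifold $F_0$ of dimension $2k$, and the covering $\cY_{S,A}\to\cY_{S,A}/Q_0$ gives a map $F_0\to BQ_0\to BQ$.

\begin{definition}\label{def:invariant}
For $\eta\in H^{2k}(Q;\Z)$ put
\[
I_{S,A}(\eta):=\frac{\langle\eta,[F_0]\rangle}{[Q:Q_0]}\in\Q .
\]
\end{definition}

This does not depend on $Q_0$, because regular perturbations pull back along finite coverings. If $Q_0$ is normal, the $Q/Q_0$-translates of the perturbation, taken with equal weights, form a regular multisection on the quotient polyfold. So $I_{S,A}$ is the usual branched integral.

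\subsection{Aspherical targets}

\begin{lemma}\label{lem:contractible}
If $X=K$ is aspherical and $A$ is the image of $[S]$, then $\cY_{S,A}$ is weakly contractible. Consequently
\[
H^*_Q(\cY_{S,A};\Z)=H^*(Q;\Z).
\]
\end{lemma}

\begin{proof}
Fix an oriented surface $\Sigma$ of genus $g$ with Teichm\"uller space $\mathcal T$. Let $\mathcal H$ be the space of $H^3$ maps $\Sigma\to X_S$ homotopic to a given homotopy equivalence of degree one. Since $X_S$ is a $K(S,1)$, the space $\mathcal H$ is aspherical, and its fundamental group is the center of $S$. The mapping class group permutes the homotopy classes of such equivalences simply transitively, by the Dehn--Nielsen--Baer theorem.

Using the description of the space of complex structures in \cite{EE}, we get $\cY_{S,A}\cong\mathcal T\times\mathcal H$ for $g\geq2$, and both factors are weakly contractible. For $g=1$ we get $\cY_{S,A}\cong\mathcal T\times(\mathcal H/T^2)$. Here $T^2$ acts freely by translations, and the inclusion of an orbit in $\mathcal H$ is a weak equivalence.
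\end{proof}

\section{Simple type for incompressible curves}\label{sec:main}

Throughout this section $m=\dim K$. Every subgroup of $\pi$ is torsion-free and has cohomological dimension at most $m$.

\subsection{Normalizers of surface subgroups}\label{subsec:groups}

Let $S$ be an essential surface subgroup. Fix $w\in H^2(K;\Z)$ with $a:=w([S])>0$.

\begin{lemma}\label{lem:vcd}
The order of every finite subgroup of $Q(S)$ divides $a$. The group $Q(S)$ is virtually torsion-free, and $\vcd Q(S)\leq m-2$.
\end{lemma}

\begin{proof}
Let $\Phi\subset Q(S)$ be finite, with preimage $\hat S\subset\pi$. The group $\hat S$ is torsion-free and contains $S$ with finite index, so it is a Poincar\'e duality group of dimension two \cite[\S~VIII.10]{Bro}. It is orientable, because $[S]$ has nonzero image in $H_2(\hat S;\Q)$. Thus $a=|\Phi|\cdot w([\hat S])$.

Next we find a subgroup $Q_0\subset Q(S)$ of finite index and finite cohomological dimension. Let $Z\subset\pi$ be the centralizer of $S$. If $g\geq2$, the kernel of $Q(S)\to\Out(S)$ is isomorphic to $Z$. We take for $Q_0$ the preimage of a torsion-free subgroup of finite index in the mapping class group.

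If $g=1$, define a homomorphism $\varphi:Z\to\Hom(S,\Z)$ by letting $\varphi(z)(t)$ be the value of $w$ on the torus spanned by the commuting elements $z$ and $t$. Its restriction to $S$ is injective with finite cokernel, since $a\ne0$. So $Z_0=\ker\varphi$ meets $S$ trivially, and $SZ_0$ has finite index in $Z$. Moreover $Z_0$ is normal in $N_\pi(S)$. Hence $Q(S)/Z_0$ maps to $SL_2(\Z)$ with finite kernel, and therefore has a free subgroup of finite index. We take for $Q_0$ its preimage in $Q(S)$.

In both cases let $r<\infty$ be the cohomological dimension of $Q_0$, and let $N_0\subset\pi$ be the preimage of $Q_0$. For any $Q_0$-module $R$, the corner of the Hochschild--Serre spectral sequence gives
\[
H^{r+2}(N_0;R)\cong H^r(Q_0;H^2(S;R))=H^r(Q_0;R).
\]
This is nonzero for some $R$, so $r+2\leq m$.
\end{proof}

\begin{lemma}\label{lem:cover}
Let $p$ be an odd prime not dividing $a$. There are a normal subgroup $S'\subset S$ of index $p$, and a subgroup $\Gamma\subset Q(S')$ of finite index containing $C:=S/S'$, with the following properties.
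\begin{enumerate}
\item $\Gamma$ has a torsion-free normal subgroup $\Gamma_0$ whose index is a power of $p$.
\item Every nontrivial finite subgroup of $\Gamma$ has order $p$.
\item $Q_1:=N_\Gamma(C)/C$ is a torsion-free subgroup of $Q(S)$ of finite index prime to $p$.
\item $N_\Gamma(C)\cong C\times Q_1$, compatibly with the projection to $Q_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The group $Q(S)$ permutes the normal subgroups of index $p$ in $S$. Their number is $(p^{2g}-1)/(p-1)\equiv1\pmod p$. Choose $S'$ in an orbit whose size is prime to $p$, and orient it so that $[S']$ maps to $p[S]$. The normalizer of $C$ in $Q(S')$ is
\[
R=(N_\pi(S)\cap N_\pi(S'))/S'.
\]
So $R/C$ is the stabilizer of $S'$ in $Q(S)$, and has index prime to $p$.

By Lemma~\ref{lem:vcd} there is a surjection $q:Q(S')\to G$ onto a finite group with torsion-free kernel $\Gamma_0$. Let $H\subset G$ be a Sylow $p$-subgroup containing a Sylow $p$-subgroup of $q(R)$. It contains $q(C)$, which is a normal $p$-subgroup of $q(R)$. Put $\Gamma=q^{-1}(H)$, so that (1) holds.

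A finite subgroup of $\Gamma$ embeds in $H$, and by Lemma~\ref{lem:vcd} its order divides $w([S'])=pa$. This proves (2), and shows that $Q_1$ is torsion-free. The index of $N_\Gamma(C)=R\cap\Gamma$ in $R$ is $[q(R):q(R)\cap H]$, which is prime to $p$. This proves (3).

The conjugation action of $N_\Gamma(C)$ on $C$ factors through a $p$-group, so it is trivial. Let $N_1\subset\pi$ be the preimage of $N_\Gamma(C)$, and consider
\[
1\to S\to N_1\to Q_1\to1 .
\]
The character $S\to C\cong\F_p$ is $Q_1$-invariant. Multiplication by $a^{-1}w$, followed by integration along the fiber, is a left inverse of the inflation $H^2(Q_1;\F_p)\to H^2(N_1;\F_p)$. By the five-term exact sequence, the character extends to $N_1$. The extension descends to a retraction $N_\Gamma(C)\to C$, which proves (4).
\end{proof}

\subsection{A Conner--Floyd lemma}\label{subsec:cf}

We use the following result on Farrell cohomology.

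\begin{theorem}[{Brown, \cite[\S~X.3, Cor.~X.7.4]{Bro}}]\label{thm:brown}
Let $\Gamma$ have finite virtual cohomological dimension and no subgroup $(\Z/p)^2$. For $j>\vcd\Gamma$, restriction gives an isomorphism
\[
H^j(\Gamma;\F_p)\cong\prod_{P}H^j(N_\Gamma(P);\F_p),
\]
where $P$ runs over the conjugacy classes of subgroups of order $p$.
\end{theorem}

Dually, $\bigoplus_P H_j(N_\Gamma(P);\F_p)\to H_j(\Gamma;\F_p)$ is an isomorphism in these degrees.

Let $C$ be cyclic of odd prime order, with a fixed generator. A real representation of $C$ without invariants has a unique invariant complex structure in which all eigenvalues of the generator have positive imaginary part. We call this complex structure, and its orientation, \textbf{standard}. The fixed set of $C$ in an oriented manifold or vector space is oriented by giving its normal bundle the standard orientation.

\begin{lemma}\label{lem:cf}
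Let $p$ be an odd prime and $k\geq1$. Let $\Gamma$ be a group with $\vcd\Gamma\leq2kp-2$, all of whose nontrivial finite subgroups have order $p$. Suppose $\Gamma$ acts smoothly and properly on an oriented manifold $U$, and linearly on an oriented vector space $V$, preserving the orientations. Let $s:U\to V$ be a smooth equivariant map with cocompact zero set. Assume that $\dim U-\dim V=2kp$, and that
\begin{equation}\label{eq:rep}
T_yU-V=2k\cdot\R[P]
\end{equation}
as virtual representations whenever $P$ has order $p$ and fixes $y\in s^{-1}(0)$.

Let $C\subset\Gamma$ have order $p$, with $N_\Gamma(C)=C\times Q_1$, and let $s^C$ be the section over $U^C/Q_1$ induced by $s:U^C\to V^C$. Then
\[
\langle\eta,e(s^C)\rangle=0\qquad\text{for every }\eta\in H^{2k}(Q_1;\F_p).
\]
\end{lemma}

\begin{proof}
After shrinking $U$, we may assume \eqref{eq:rep} at all fixed points. All perturbations below are equivariant and have cocompact support.

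\smallskip\noindent\emph{Transversality.}
The sets $U^P$, for $P$ of order $p$, form a locally finite family of disjoint submanifolds, and $N_\Gamma(P)/P$ acts freely on $U^P$. We can therefore perturb $s$ so that each restriction $U^P\to V^P$ is transverse to zero. Its zero set $Z^P$ has dimension $2k$.

At $y\in Z^P$, the normal derivative of $s$ is a $P$-equivariant map $T_yU/T_yU^P\to V/V^P$. By \eqref{eq:rep}, the space of such maps has the form
\[
\bigoplus_{j=1}^{(p-1)/2}\Hom_\C(\C^{r_j+2k},\C^{r_j}).
\]
The maps which are not surjective form a finite union of submanifolds of real codimension at least $2(2k+1)$. This exceeds $\dim Z^P$. So by adding to $s$ a generic term which is linear in the normal directions, suitably cut off, we make the normal derivative surjective along all of $Z^P$. Now $s$ is transverse near the fixed sets. Elsewhere $\Gamma$ acts freely, and a last perturbation makes $s$ transverse everywhere.

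\smallskip\noindent\emph{The links bound.}
The zero set $Z$ is an oriented manifold of dimension $2kp$ with a proper cocompact action of $\Gamma$. Remove invariant tubular neighborhoods of the sets $Z^P$ and divide by $\Gamma$. The result is a compact oriented manifold $W$ with a map to $B\Gamma$. Its boundary is the disjoint union, over finitely many conjugacy classes, of the manifolds
\[
\Lambda_P=\mathbb S(\nu_P)/N_\Gamma(P),
\]
where $\mathbb S(\nu_P)$ is the normal sphere bundle of $Z^P$ in $Z$. The map $\Lambda_P\to B\Gamma$ factors through $BN_\Gamma(P)$. The classes $[\Lambda_P]$ sum to zero in $H_{2kp-1}(\Gamma;\F_p)$, and $2kp-1>\vcd\Gamma$. By Theorem~\ref{thm:brown},
\begin{equation}\label{eq:link}
[\Lambda_C]=0\in H_{2kp-1}(C\times Q_1;\F_p).
\end{equation}

\smallskip\noindent\emph{Evaluation.}
The closed manifold $F=Z^C/Q_1$ represents $e(s^C)$. Each fiber of $\nu_C$ is the representation $\rho=2k(\R[C]-\R)$, with its standard orientation. So $\Lambda_C\to F$ is an oriented bundle whose fiber is the lens space $\mathbb S(\rho)/C$. Let $\theta\in H^{2k(p-1)-1}(C;\F_p)$ be the class with value $1$ on this lens space. On $\Lambda_C$ the class $\eta$ is pulled back from $F$, and integration along the fiber gives
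\[
\langle\theta\times\eta,[\Lambda_C]\rangle=\pm\langle\eta,[F]\rangle .
\]
The left side vanishes by \eqref{eq:link}.
\end{proof}

\subsection{Cyclic covers and the vanishing of the invariants}\label{subsec:proof}

A nonzero rational number has positive $p$-adic valuation for only finitely many primes. So Theorem~\ref{thm:main} follows from the next statement.

\begin{theorem}\label{thm:divisible}
Under the hypotheses of Theorem~\ref{thm:main}, let $p$ be an odd prime with $2kp\geq m$ which divides neither $a$ nor the order of the torsion of $H_2(X;\Z)$. Then $I_{S,A}(\eta)\in p\Z_{(p)}$ for every $\eta\in H^{2k}(Q(S);\Z)$.
\end{theorem}

\begin{proof}
There are five steps.

\step{1}{We pass to a cyclic cover.}

Take $S'$, $\Gamma$, $\Gamma_0$, $C$, and $Q_1$ from Lemma~\ref{lem:cover}, and put $\cY'=\cY_{S',pA}$. The genus $g'$ of $S'$ satisfies $g'-1=p(g-1)$. By \eqref{eq:k}, the section $\delbar_J$ has index $2kp$ on $\cY'$. By Lemma~\ref{lem:type}, $\Gamma$ acts properly on $\cY'$ and cocompactly on the zero set. Applying Lemma~\ref{lem:vcd} to $S'$ gives
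\[
\vcd\Gamma\leq m-2\leq 2kp-2 .
\]

\step{2}{We identify the fixed curves.}

Suppose a subgroup $P\subset\Gamma$ of order $p$ fixes the class of $\tilde u':\Sigma'\to X_{S'}$. Since $\tilde u'$ has no automorphisms, there is a unique holomorphic action of $P$ on $\Sigma'$ for which $\tilde u'$ is equivariant. This action is free, because $P$ acts freely on $X_{S'}$. So $u'$ is an unbranched $p$-fold cover of a curve $u:\Sigma'/P\to X$.

If $P=C$, then $u$ comes with a lift to $X_{S'}/C=X_S$, and $\Sigma'/C\to K_S$ is a homotopy equivalence of degree one. The class $A_1$ of $u$ satisfies $pA_1=pA$, so $A_1=A$ by the choice of $p$. Conversely, an element of $\cY_{S,A}$ pulls back along $X_{S'}\to X_S$ to a fixed point of $C$. Thus
\begin{equation}\label{eq:fixed}
(\cY')^C=\cY_{S,A},
\end{equation}
compatibly with the actions of $Q_1$.

This identification respects the Fredholm problems. A chart of \cite{HWZGW} centered at a fixed curve is given by a deformation of the complex structure and a vector field along the map, subject to constraints at an invariant finite set of points. The group $C$ acts linearly in this chart. The invariant data are exactly those pulled back from $\Sigma'/C$, and they form a chart at the quotient curve. In the same way, the invariant $(0,1)$-forms are those pulled back from $\Sigma'/C$, and $\delbar_J$ commutes with pullback.

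\step{3}{We choose an equivariant reduction.}

By Lemma~\ref{lem:reduction}, the section $\delbar_J$ over $\cY'/\Gamma_0$ has a reduction which is equivariant for the finite group $\Gamma/\Gamma_0$. Lift it to $\cY'$. We obtain a manifold $U\subset\cY'\times V$ with a proper $\Gamma$-action, and an equivariant map $s:U\to V$ with cocompact zero set. The orientation of $V$ is preserved because $\Gamma/\Gamma_0$ has odd order. Hence so is that of $U$. At a zero fixed by $P$, the virtual representation $T_yU-V$ is the equivariant index of the linearization of $\delbar_J$. By Step 2 and Proposition~\ref{prop:index}, it satisfies \eqref{eq:rep}.

\step{4}{We pull the reduction back to the original moduli problem.}

Let $Q_2\subset Q_1$ be the image of $N_\Gamma(C)\cap\Gamma_0$. It has finite index and acts trivially on $V^C$. For $v\in V^C$, the section $\lambda(v)$ is $C$-invariant. By \eqref{eq:fixed} it restricts to an $\mathrm{sc}^+$-section over $\cY_{S,A}/Q_2$. These sections span the cokernels, since taking $C$-invariants is exact. So $(U^C/Q_2,V^C,s)$ is a reduction of $\delbar_J$ over $\cY_{S,A}/Q_2$.

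By Proposition~\ref{prop:index}, its natural orientation differs from its orientation as a fixed set by a sign which is the same at every point. We apply Lemma~\ref{lem:reduction} and divide by the degree of the covering $U^C/Q_2\to U^C/Q_1$. This gives
\begin{equation}\label{eq:compare}
\langle\eta,e(s^C)\rangle=\pm[Q(S):Q_1]\cdot I_{S,A}(\eta).
\end{equation}

\step{5}{We conclude.}

By Steps 1 and 3 and Lemma~\ref{lem:cover}, the hypotheses of Lemma~\ref{lem:cf} hold. So the left side of \eqref{eq:compare} is an integer divisible by $p$. The index $[Q(S):Q_1]$ is prime to $p$, and the theorem follows.
\end{proof}

\subsection{Aspherical manifolds and genus one}\label{subsec:corollaries}

\begin{proof}[Proof of Corollary~\ref{cor:aspherical}]
There are no nonconstant $J$-holomorphic spheres, since $\pi_2(X)=0$. If $\omega(A)\leq0$ the component contains no $J$-curves, and if $k<0$ the perturbed moduli space is empty. Otherwise the component consists of the curves of one essential type $S$. The real cohomology of a closed orbifold $\cO$ is spanned by integral classes of its underlying space. By Lemma~\ref{lem:contractible}, the pullback of such a class comes from $H^*(Q(S);\Z)$. Now apply Theorem~\ref{thm:main} with $K=X$.
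\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:genus-one}]
We may assume $k=c_1(A)>0$ and $\omega(A)>0$. Every unmarked stable $J$-curve of genus one and class $A$ has smooth domain. It is $\pi_1$-injective: otherwise the image of $\Z^2$ in the torsion-free group $\pi_1(X)$ would be cyclic, and the area would be zero. So the moduli space is a finite union of pieces, each of a fixed essential type.

With $\ell$ marked points the only new components are constant spheres, which are unobstructed. As usual, the marked virtual cycle is then the total space of a bundle over the unmarked one, whose fiber is the Fulton--MacPherson space of $\ell$ points on the domain. This bundle is defined equivariantly over all of $\cY_{S,A}$, and it maps to $X^\ell\times\overline{\mathcal M}_{1,\ell}$. Integrating an integral insertion along its fiber gives a class in $H^*_Q(\cY_{S,A};\Z)=H^*(Q;\Z)$. By Theorem~\ref{thm:main} this class pairs to zero with the unmarked cycle.
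\end{proof}

\section{Symplectic hypersurfaces}\label{sec:hypersurfaces}

In this section $X$ is closed and aspherical, and $D\subset X$ is a symplectic hypersurface. We fix a compatible $J$ which preserves $TD$. Neither $X$ nor $D$ contains a nonconstant $J$-holomorphic sphere. So Theorem~\ref{thm:main} applies to both, with $K=X$.

Let $S\subset\pi_1(X)$ be a surface subgroup of genus $g$ and positive area. Write $A$ for the image of $[S]$, and put $Q=Q(S)$, $\cY=\cY_{S,A}$, and $d=D\cdot A$. Let $\cY_D\subset\cY$ consist of the curves contained in $D$. Write $I^X$ for $I_{S,A}$, and $I^D$ for the sum of the invariants of $D$ over all classes which map to $A$. The sum is finite by Gromov compactness. The virtual dimensions $2k_X$ and $2k_D$ are related by
\begin{equation}\label{eq:dimensions}
k_X=k_D+d+1-g .
\end{equation}
By definition, $\#(X,S)=I^X(1)$ if $k_X=0$, and $\#(X,S)=0$ otherwise. The same applies to $D$.

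\subsection{Comparison of the invariants of a manifold and a hypersurface}

Choose a complex line bundle $L\to X$ with a section $\tau$ whose zero set is $D$, such that $\nabla\tau:TX|_D/TD\to L|_D$ is a complex linear isomorphism. For any connection $\nabla$, the $(0,1)$-part of $\nabla\tau$ vanishes along $D$. By Hadamard's lemma it equals $B\tau$, for a one-form $B$ with values in the real endomorphisms of $L$. Replacing $\nabla$ by the real connection $\nabla-B$, we may assume that $\nabla\tau$ is complex linear everywhere.

For every curve $u$ we obtain a real Cauchy--Riemann operator $D^L_u=(u^*\nabla)^{0,1}$ on $u^*L$, and
\begin{equation}\label{eq:section}
D^L_u(u^*\tau)=\nabla\tau(\delbar_Ju).
\end{equation}
Linearizing \eqref{eq:section} shows that, for a $J$-curve in $D$, the operator $D^L_u$ is the normal part of the linearization of $\delbar_J$.

By Proposition~\ref{prop:line}, if $d<0$ the cokernels of the $D^L_u$ form a $Q$-equivariant bundle $E^-$ over $\cY$. If $d>2g-2$, their kernels form a $Q$-equivariant bundle $E^+$. Both are oriented by deforming the operators to their complex linear parts. By Lemma~\ref{lem:contractible}, their Euler classes lie in $H^*(Q;\Z)$.

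The next statement is the form taken in our setting by the standard functoriality of virtual classes; compare \cite{KKP}.

\begin{proposition}\label{prop:comparison}
\leavevmode
\begin{enumerate}
\item If $d<0$ and $k_X=0$, then $\#(X,S)=I^D(e(E^-))$.
\item If $d>2g-2$ and $k_D=0$, then $\#(D,S)=I^X(e(E^+))$.
\end{enumerate}
\end{proposition}

\begin{proof}
We work modulo a torsion-free subgroup of finite index in $Q$. Choose a reduction $(U_D,V_D,s_D)$ over $\cY_D$ whose sections extend to $\cY$. Add further sections to obtain a reduction $(U,V,s)$ over $\cY$. Then $V_D\subset V$, and $U_D\subset U$ is a submanifold with normal bundle $\nu$. At a $J$-curve $u$ in $D$, the snake lemma gives an exact sequence
\begin{equation}\label{eq:snake}
0\to\ker D^L_u\to\nu\xrightarrow{\ ds\ }V/V_D\to\coker D^L_u\to0 .
\end{equation}
It is compatible with the orientations, since all of them come from deformation to complex linear operators.

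If $d<0$, then \eqref{eq:section} and the injectivity of $D^L_u$ show that every $J$-curve in $\cY$ lies in $D$. By \eqref{eq:snake}, Lemma~\ref{lem:excess} applies with $O=E^-$. This proves (1).

If $d>2g-2$, let $\kappa$ be the section of $E^+$ over $U$ which assigns to $u$ the $L^2$-projection of $u^*\tau$ to $\ker D^L_u$. Here the domain carries its constant curvature metric of area one. For a $J$-curve, $\kappa(u)=u^*\tau$ by \eqref{eq:section}. So the zeros of the section $(s,\kappa)$ of $V\oplus E^+$ are exactly the $J$-curves in $D$. On $U_D$ this section equals $(s_D,0)$. The derivative of $\kappa$ is the identity on $\ker D^L_u\subset\nu$, so by \eqref{eq:snake} the normal derivative of $(s,\kappa)$ is an isomorphism. Lemma~\ref{lem:excess} now gives
\[
e(s_D)=e(s,\kappa)=e(E^+)\cap e(s),
\]
which proves (2).
\end{proof}

\subsection{Positivity and adjunction}

\begin{proof}[Proof of Theorem~\ref{thm:hypersurface}]
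Suppose $k_X=0$ and $d<0$. Then $k_D=g-1-d>0$ by \eqref{eq:dimensions}. Theorem~\ref{thm:main}, applied to the inclusion $D\to X$, gives $I^D(e(E^-))=0$. So $\#(X,S)=0$ by Proposition~\ref{prop:comparison}.

Suppose $k_D=0$ and $d>2g-2$. Then $k_X=d+1-g>0$. Theorem~\ref{thm:main}, applied to $X$, gives $I^X(e(E^+))=0$. So $\#(D,S)=0$.
\end{proof}

\subsection{Products with a torus}

\begin{proof}[Proof of Corollary~\ref{cor:product}]
For (1), let $X=T^2\times M$ and $S=\pi_1(T^2)$. For a product almost complex structure, a $J$-curve of type $S$ maps isomorphically to $T^2$. Its projection to $M$ is null-homotopic, hence constant. So the moduli space is $M$. The linearization has kernel $TM$ and cokernel $H^{0,1}(T^2)\otimes TM$, and Lemma~\ref{lem:excess} gives $\#(X,S)=\chi(M)\neq0$. This number is constant along deformations of $(\omega,J)$, since the compactness in Lemma~\ref{lem:type} holds along the whole path. Now apply Theorem~\ref{thm:hypersurface}(1).

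For (2), let $D=T^2\times M\subset X$. The torus has positive area, so its fundamental group maps isomorphically to a surface subgroup $S\subset\pi_1(X)$. For the product complex structure, every nonconstant holomorphic torus in $D$ covers some $T^2\times\{y\}$. A curve of type $S$ has the area of $T^2$, so it covers with degree one. As before, $\#(D,S)=\chi(M)\neq0$. Theorem~\ref{thm:hypersurface}(2) gives $D\cdot[T^2]\leq0$.
\end{proof}

\appendix

\section{The linearized Cauchy--Riemann operator on a cyclic cover}\label{appx}

We first recall a standard fact about line bundles.

\begin{proposition}[{\cite{HLS}, \cite[Thm.~C.1.10]{MS}}]\label{prop:line}
A real Cauchy--Riemann operator on a complex line bundle of degree $d$ over a closed Riemann surface of genus $g$ has index $2(d+1-g)$. It is injective if $d<0$ and surjective if $d>2g-2$.
\end{proposition}

For a nonconstant $J$-curve $u:\Sigma\to X$, let $D_u$ be the linearized operator on $u^*TX$ with the domain held fixed. Let $\mathbf D_u$ be the linearization of the polyfold section $\delbar_J$, which also accounts for deformations and automorphisms of $\Sigma$. Then
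\begin{equation}\label{eq:index}
\Ind\mathbf D_u=\Ind D_u+H^1(\Sigma,T\Sigma)-H^0(\Sigma,T\Sigma),
\end{equation}
equivariantly for the automorphisms of $u$, and there is a corresponding isomorphism of determinant lines. The natural orientation is obtained by deforming $D_u$ linearly to its complex linear part.

\begin{proposition}\label{prop:index}
Let $u$ have virtual dimension $2k$. Let $\phi:\Sigma'\to\Sigma$ be a connected unbranched cover with deck group $P$ of odd prime order $p$, and put $u'=u\circ\phi$. Then the $P$-invariant part of $\mathbf D_{u'}$ is $\mathbf D_u$, and
\[
\Ind\mathbf D_{u'}=2k\cdot\R[P].
\]
The natural orientation of $\mathbf D_{u'}$ is $(-1)^{k(p-1)/2}$ times the product of the natural orientation of $\mathbf D_u$ and the standard orientations of the nontrivial isotypic parts of the kernel and cokernel.
\end{proposition}

\begin{proof}
Invariant sections and forms are pulled back from $\Sigma$, which gives the first claim.

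The deformation of $D_{u'}$ to its complex linear part is $P$-equivariant, and on invariants it is the corresponding deformation of $D_u$. On the nontrivial isotypic parts, every operator in the deformation is complex linear for the standard complex structure. So the equivariant index is constant, and the standard orientations vary continuously. We may therefore assume that $D_u$ is complex linear.

We have $\phi_*\C=\bigoplus_\chi L_\chi$, a sum of flat line bundles indexed by the characters of $P$. By \eqref{eq:index} and Riemann--Roch for $u^*TX\otimes L_\chi$ and $T\Sigma\otimes L_\chi$, each character occurs in the complex index with multiplicity
\[
c_1(A)+n(1-g)+(3g-3)=k .
\]
So the index is $k\cdot\C[P]$, which is $2k\cdot\R[P]$ as a real representation.

The nontrivial characters form $(p-1)/2$ conjugate pairs. On each pair, the standard complex structure agrees with the given one on one eigenspace and is opposite to it on the other. So each pair contributes the sign $(-1)^k$.
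\end{proof}

\end{document}
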